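# Tight Bounds for Linear Probing with Linear Hashing via GCD Sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear probing is often paired with a linear hash function, such as multiply-shift or $x\mapsto((sx+t)\bmod p)\bmod m$. The worst-case expected query time of this pairing has remained undetermined. For $n$ keys at constant load, the known lower bound is $\Omega(\log n)$. The known upper bounds are $O(\sqrt n)$ in general and $n^{o(1)}$ for one variant. We show that, for multiply-shift on a universe of size $n^{1+\beta}$, the query time is
$$\exp\Big((\kappa(\beta)+o(1))\sqrt{\log n/\log\log n}\Big)$$
for an explicit constant $\kappa(\beta)>0$. We also find the sharp rate for unrestricted universes. Both results hold for modular hashing with a large prime $p\equiv-1\pmod m$, which covers Mersenne primes with power-of-two tables. The lower bound adapts two reductions that Bakshi, Conway, Komlós, Kuszmaul, and Westover used for the maximum load, with GCD sums in the role of arithmetic Kakeya sets. Finally, we show that the prime matters. On polynomial universes, no large prime is worse by more than a constant factor in the exponent, while a random prime gives time $O(\log n\,(\log\log n)^2)$ in a table of prime size.

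## 1 Introduction

A linear-probing hash table stores $n$ keys from a universe $[u]=\{0,\dots,u-1\}$ in a cyclic array of $m$ slots. To insert or look up a key $q$, it scans the slots $h(q),h(q)+1,\dots$ until it meets $q$ or an empty slot. If $h$ is fully random and the load $n/m$ is bounded away from $1$, each operation takes constant expected time [13].

Implementations use much simpler hash functions. Two standard choices are ***multiply-shift*** [8] and ***modular linear hashing*** [7]:
$$h^{\rm ms}_{s,t}(x)=\Big\lfloor \frac mP\big((sx+t)\bmod P\big)\Big\rfloor,\qquad h^{\rm mod}_{s,t}(x)=\big((sx+t)\bmod p\big)\bmod m .$$
Here $s,t$ are independent uniform residues, $p$ is prime, and $P$ is usually a power of two. We allow any integer $P\ge mu$, which includes the usual double-word choice $P=u^2$ with $m\le u$.

Carter and Wegman [7] already asked for their analysis of universal hashing to be extended to linear probing. Pagh, Pagh, and Ružić [14] showed that modular hashing can take $\Omega(\log n)$ expected time per operation. Pătraşcu and Thorup [15] proved the same for multiply-shift. They also proved that every pairwise independent family has expected query time $O(\sqrt n)$. For $h^{\rm ms}$ with a large prime modulus, Knudsen [12] lowered this to $n^{o(1)}$, using a variance bound that loses a factor $\exp(O(\sqrt{\log n\log\log n}))$. These results leave open whether the query time of either family is logarithmic, or even polylogarithmic.

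**This paper: The growth rate of the query time.** We show that it is not polylogarithmic, and we determine it up to a factor $1+o(1)$ in the exponent. For multiply-shift at constant load with $u=n^{1+\beta}$, the worst-case expected query time is
$$\exp\left((\kappa(\beta)+o(1))\sqrt{\frac{\log n}{\log\log n}}\right),\qquad \kappa(\beta)=2\min_{z>0}\sqrt{\frac{(1+\beta z)\log z}{z-1}}. \tag{1}$$
For example, $\kappa(1)=2\sqrt2$. When $u$ is large enough in terms of $n$, the time is
$$\exp\left((2\sqrt2+o(1))\sqrt{\frac{\log n\,\log\log\log n}{\log\log n}}\right). \tag{2}$$
The same formulas hold for modular hashing when $p\ge mu$ and $p\equiv-1\pmod m$.

Our starting point is the maximum-load lower bound of Bakshi et al. [2]. They first replace modular hashing by multiplication with a real number $a$. They then observe that an arithmetic progression with difference $d$ collapses into a few slots when $ad$ is nearly an integer. A small set containing progressions with many differences is therefore a bad key set.

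Both steps change for linear probing. The first step permutes the slots, so we must keep track of the permutation. In the second step, a collapse slows a query only if it happens next to the query's slot, so we use progressions that pass through the query key. The right way to count these turns out to be a *GCD sum*, an object studied in connection with large values of the Riemann zeta function.

**An equivalence for every key set.** We also prove a converse. For every key set and query, the expected query time agrees with a normalized GCD sum up to factors polylogarithmic in $u$. Formula (2) rests on a theorem of de la Bretèche and Tenenbaum [5]. Formula (1) requires a new estimate for GCD sums in a polynomial range.

**The role of the prime.** For other primes, the permutation of the slots cannot be ignored. We prove an upper bound of $\exp(O(\sqrt{\log u/\log\log u}))$ for every prime $p\ge m^3u$. We know of no earlier bound below $O(\sqrt n)$ for this family. On polynomial universes, the query time for the worst such prime is thus $\exp(\Theta(\sqrt{\log n/\log\log n}))$. In contrast, if $m$ is prime and $p$ is random, the time drops to $O(\log n\,(\log\log n)^2)$. We do not determine the time for each individual prime, and we do not treat moduli below $mu$.

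**Roadmap.** Section 2 defines three problems and proves the reductions between them. Section 3 proves the converse and deduces (1) and (2). Section 4 treats general and random primes. Appendix A contains the new GCD estimate.

### 1.1 Related Work

**Maximum load.** Bakshi et al. [2] use the arithmetic Kakeya sets of Green and Ruzsa [10] to force maximum load $\exp(\Omega(\log n/\log\log n))$. They report that Zamir obtained this bound independently. Real linear hashing comes from Westover [17]. The overloaded slot in their construction depends on the seed, so it does not give a slow fixed query. Indeed, (2) is much smaller than their bound.

**Concentration around a fixed key.** Knudsen [12] bounded the probability that two keys land near a third using the height of the ratio of their differences. Our Section 3 follows this approach. Bringmann, Fischer, and Nakos [6] sharpened his variance bound for small universes. They also showed that it is nearly optimal in general, by constructing key sets for which a single slot has large conditional variance. Such an example does not by itself imply slow queries. In the model of Section 4, the number of keys hashing to the query's slot has the same distribution for every prime, yet the query times are very different.

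**Linear probing.** Five-wise independence guarantees constant expected time [14], and four-wise independence does not [15]. We use two standard observations found in these papers: a crowded interval just behind the query makes it slow, and a slow query requires a crowded interval nearby.

**GCD sums.** The subject begins with Gál [9]. The sums that we need were estimated with increasing precision in [1, 4, 5]. Soundararajan [16] and Hilberdink [11] studied closely related quadratic forms on $\{1,\dots,u\}$. The first line of work restricts the number of integers and the second restricts their size. Formula (1) requires both restrictions at once.

## 2 From GCD Sums to Slow Queries

Throughout, $n$ is large, $u>n$, and $\varepsilon m\le n\le(1-\varepsilon)m$ for a fixed $\varepsilon>0$. Implied constants may depend on $\varepsilon$ and $\beta$. Logarithms are natural, $\mathbb T=\mathbb R/\mathbb Z$, and $\{y\}$ is the fractional part of $y$.

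**Problem 1: Query time for integer linear hashing.** Insert a set $X\subseteq[u]$ of $n$ keys in any fixed order, and let $q\in[u]\setminus X$. Write $\operatorname{cost}$ for the number of slots inspected by a search for $q$, including the final empty slot. This is also the cost of inserting $q$. The problem is to determine
$$T(n,u)=\max_{X,q}\ \mathbb E[\operatorname{cost}]$$
for $h^{\rm ms}$ and $h^{\rm mod}$.

**Problem 2: Query time for real linear hashing.** The second problem asks for the same quantity for
$$h_{a,b}(x)=\lfloor m\{ax+b\}\rfloor,\qquad a,b\in\mathbb T .$$
Call a random seed $(a,b)$ ***fine*** if $a$ is uniform either on $\mathbb T$ or on a translate of $\frac1P\mathbb Z/\mathbb Z$ with $P\ge mu$. The offset $b$ is arbitrary and may depend on $a$.

Replacing $b$ by $aq+b$ moves the query to $0$ and the keys to
$$Y=X-q\subseteq(-u,u)\setminus\{0\}.$$
We use this normalization whenever we work with $h_{a,b}$.

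**Problem 3: Many progressions through one point.** A progression through $0$ with difference $d$ lies in $d\mathbb Z$. We therefore want $|Y\cap d\mathbb Z|$ to be large for many $d$. This is measured by the ***GCD sum***
$$S(Y)=\sum_{x,y\in Y}\frac{\gcd(x,y)}{\sqrt{|xy|}}=\sum_{d\ge1}\varphi(d)\Big(\sum_{x\in Y\cap d\mathbb Z}|x|^{-1/2}\Big)^2 . \tag{3}$$
The second expression shows that $\sqrt S$ is subadditive under unions. Also, $S(Y)\ge|Y|$, and dilating $Y$ does not change $S(Y)$.

The third problem is to determine $\Gamma(n,u)$, the maximum of $S(Y)/n$ over $n$-element sets $Y\subseteq\{1,\dots,u-1\}$. For $\Gamma(n)=\sup_u\Gamma(n,u)$ the answer is known.

**Theorem 2.1** ([5, Théorème 1.1]). *As $n\to\infty$, the quantity $\Gamma(n)$ is given by (2).*

We prove the following companion result in Appendix A.

**Theorem 2.2.** *If $\beta>0$ is fixed and $u=n^{1+\beta+o(1)}$, then $\Gamma(n,u)$ is given by (1).*

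**Reduction 1: From real hashing to integer hashing.** Multiply-shift is exactly $h_{s/P,\,t/P}$, so it has a fine seed. So does the variant with $P$ even, $s$ odd, and $t=0$, provided that $P\ge2mu$. For modular hashing we use the identity of Bakshi et al. [2], with the offset retained.

**Lemma 2.3.** *Let $p>m$ be prime. There is a bijection $(s,t)\mapsto(a,b)$ from $[p]^2$ to $(\frac1p\mathbb Z/\mathbb Z)^2$ such that*
$$h^{\rm mod}_{s,t}(x)\equiv-p\cdot h_{a,b}(x)\pmod m\qquad\text{for all }x.$$
*In particular, if $p\ge mu$ and $p\equiv-1\pmod m$, then modular hashing is real hashing with a fine seed.*

*Proof.* Choose $c$ with $pc\equiv-1\pmod m$. The integer $k=(pc+1)/m$ is coprime to $p$. Set $a=sk/p$ and $b=tk/p$. With $y=sx+t$,
$$h_{a,b}(x)\equiv\lfloor myk/p\rfloor=cy+\lfloor y/p\rfloor \pmod m.$$
Multiplying by $-p$ gives $y-p\lfloor y/p\rfloor$ modulo $m$. ∎

**Reduction 2: From GCD sums to real hashing.** Suppose that $d$ divides $\mu$ keys in $[1,U]$. These keys land just behind the query when $a$ is slightly below a fraction with denominator $d$. They then cause about $\mu$ probes, and they do so on an interval of seeds of length about $\mu/(mU)$. The intervals belonging to different fractions may overlap. The point of the next proof is that their costs add up even when they do.

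**Theorem 2.4.** *Let $A\subseteq Y$ consist of integers of one sign, each of absolute value at most $U\le u$. For every fine seed,*
$$\mathbb E[\operatorname{cost}]\ge\frac1{9mU}\sum_{x,y\in A}\gcd(x,y).$$

*Proof.* Negating $a$ and all keys if necessary, assume that $A$ is positive. For $r\in\mathbb T$, let $\mu(r)=|\{x\in A:xr\in\mathbb Z\}|$ and $\delta(r)=\{r-a\}$. Then
$$\sum_r\mu(r)\le nU,\qquad \sum_r\mu(r)^2=\sum_{x,y\in A}\gcd(x,y).$$
We claim that every seed satisfies
$$\operatorname{cost}\ \ge\ \sum_r\big(\mu(r)-mU\delta(r)\big)_+ . \tag{4}$$

Let $R$ be the set of $r$ that contribute a positive term. We may assume that $R$ is nonempty. Put $\delta^*=\max_{r\in R}\delta(r)$ and $k=\lceil mU\delta^*\rceil$. Since $mU\delta^*<n<m$, we have $\delta^*<1/U$. Distinct multiples of $1/x$ are at least $1/U$ apart, so each key is counted by at most one $r\in R$. Thus $R$ accounts for $N=\sum_{r\in R}\mu(r)$ distinct keys.

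If $xr\in\mathbb Z$ with $r\in R$, then $ax\equiv-x\delta(r)\in[-k/m,0]\pmod 1$. Hence all $N$ keys hash to the slots $h(0)-k,\dots,h(0)$. None of them can pass the empty slot $h(0)+\operatorname{cost}-1$, so $N\le k+\operatorname{cost}-1$. It follows that
$$\operatorname{cost}\ge N-mU\delta^*\ge\sum_{r\in R}\big(\mu(r)-mU\delta(r)\big),$$
which is (4).

Now fix $r$. For a fine seed, $\delta(r)$ can be coupled with a uniform $\delta'\in[0,1)$ so that $\delta(r)\le\delta'+1/(mU)$. The term of (4) indexed by $r$ therefore has expectation at least $(\mu(r)-1)_+^2/(2mU)$. Every integer $\mu\ge0$ satisfies $\mu^2\le4(\mu-1)_+^2+\mu$. Consequently,
$$\sum_r\mu(r)^2\le 8mU\,\mathbb E[\operatorname{cost}]+nU\le9mU\,\mathbb E[\operatorname{cost}].\qquad∎$$

**The resulting lower bounds.** To pass from Theorem 2.4 to $S(Y)$, we need keys of comparable size.

**Corollary 2.5.** *For every fine seed:*

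1. *every $Y$ satisfies $\mathbb E[\operatorname{cost}]=\Omega\big(S(Y)/(n\log^2u)\big)$;*
2. *if $u$ is large enough in terms of $n$, then $T(n,u)=\Omega(\Gamma(n)/\log n)$.*

*Proof.* For the first claim, split $Y$ by sign and by the dyadic range of $|x|$ into $O(\log u)$ classes. Since $\sqrt S$ is subadditive, some class $A$ has $S(A)=\Omega(S(Y)/\log^2u)$. Let $U=\max_{x\in A}|x|$. Then $\sqrt{|xy|}\ge U/2$ on $A$, so Theorem 2.4 gives $\mathbb E[\operatorname{cost}]\ge S(A)/(18m)$.

For the second claim, take a set $Y$ of $n$ positive integers with $S(Y)\ge n\Gamma(n)/2$. Let $Y_i=Y\cap[2^i,2^{i+1})$ and $D=\lceil2\log_2n\rceil$. If $|i-j|>D$, each pair in $Y_i\times Y_j$ contributes at most $1/n$ to $S(Y)$. For any $i,j$, these pairs contribute at most $(S(Y_i)+S(Y_j))/2$ in total, by (3). Hence
$$S(Y)\le n+(2D+1)\sum_iS(Y_i)\le(2D+2)\sum_iS(Y_i).$$
For large $K$, choose primes $\lambda_i\in(2^{K-i},2^{K-i+1})$ that exceed $\max Y$, one for each nonempty $Y_i$. The sets $\lambda_iY_i$ are disjoint. Their union $A$ lies in $(2^K,2^{K+2})$ and has $S(A)\ge\sum_iS(Y_i)$. Apply Theorem 2.4 to the key set $A$ with $q=0$ and $U=2^{K+2}$. ∎

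## 3 A Converse for Problems 2 and 3

The GCD sum also bounds the query time from above.

**Theorem 3.1.** *For every fine seed and every $Y$,*
$$\mathbb E[\operatorname{cost}]=O\big(S(Y)\log n/n\big).$$

The proof has two steps. The first reduces the query time to the number of keys near the query, and applies to any hash function. The second bounds the second moment of that number.

A ***window*** is an integer interval of the form $\{0\}$, $[1,j]$, or $[-j,-1]$, where $1\le j<m$. For a window $I$, let $Z_I$ count the keys $x\in X$ for which $h(x)-h(q)$ is congruent modulo $m$ to an element of $I$.

**Lemma 3.2.** *Let $\Delta\ge1$. Suppose that, for every $L\ge1$ and every window with $|I|\le3L$,*
$$\Pr\big[Z_I\ge n|I|/m+\varepsilon L/4\big]\le\Delta/L .$$
*Then $\mathbb E[\operatorname{cost}]=O(\Delta\log n)$.*

*Proof.* Let $R$ be the length of the maximal run of occupied slots containing $h(q)$, with $R=0$ if that slot is empty. Then $\operatorname{cost}\le R+1$. Suppose that $L\le R<2L$ and that the run covers the offsets $[-i,j]$ from $h(q)$. The slot before the run is empty, so all $R$ keys in the run hash into it.

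Round $i$ and $j$ up to multiples of $\lceil\varepsilon L/8\rceil$, capping them at $m-1$. This covers the run by at most three windows, of total length at most $R+\varepsilon L/4$. Their values of $n|I|/m$ sum to at most
$$(1-\varepsilon)(R+\varepsilon L/4)\le R-3\varepsilon L/4 .$$
One of them therefore has $Z_I\ge n|I|/m+\varepsilon L/4$. Only $O(1/\varepsilon)$ windows can arise for a given $L$, so $\Pr[L\le R<2L]=O(\Delta/L)$. Multiply by $2L$ and sum over the powers of two $L\le n$. ∎

For $x,y\in Y$, write $g=\gcd(x,y)$, $x'=x/g$, and $y'=y/g$. The ***height*** of the pair is $H=\max(|x'|,|y'|)$. Note that $1/H\le\gcd(x,y)/\sqrt{|xy|}$.

**Lemma 3.3.** *Let $J\subseteq\mathbb T$ be an open arc of length $\theta\in[1/m,1]$, and let $Z=|\{y\in Y:ay\in J\}|$. For a fine seed,*
$$\mathbb E\big[(Z-n\theta)^2\big]\le9\theta S(Y).$$

*Proof.* Fix $x,y\in Y$, possibly equal, with $|x'|=H$. Let $E=\{\tau\in\mathbb T:x'\tau\in J,\ y'\tau\in J\}$. If $\tau$ is uniform and we condition on $x'\tau$, then $y'\tau$ is uniform on a translate of $\frac1H\mathbb Z/\mathbb Z$. Hence $E$ has measure at most $\theta(\theta+1/H)$.

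The condition $x'\tau\in J$ defines $H$ arcs. Their images under multiplication by $y'$ have length at most $\theta$ and are spaced $1/H$ apart. At most $2\theta H+1$ of the images meet $J$, each in at most two pieces. So $E$ is a union of at most $4\theta H+2$ arcs.

The point $ga$ is uniform on $\mathbb T$ or on an evenly spaced set of at least $mu/g\ge mH$ points. The probability that it lies in a given arc is thus within $1/(mH)$ of the arc's length. Therefore
$$\Pr[ax\in J,\ ay\in J]\le\theta^2+\frac\theta H+\frac{4\theta H+2}{mH}\le\theta^2+\frac{3\theta}H+\frac{4\theta}m .$$
In the same way, $\Pr[ay\in J]\ge\theta-1/m$. Expanding the square gives
$$\mathbb E\big[(Z-n\theta)^2\big]\le3\theta S(Y)+6\theta n^2/m,$$
and $n^2/m\le n\le S(Y)$. ∎

*Proof of Theorem 3.1.* If $h(y)-h(0)\equiv i\pmod m$, then $ay$ is at distance less than $1/m$ from $i/m$. So $Z_I\le Z$ for an arc of length $\theta=(|I|+1)/m$ that does not depend on $b$. Here $n\theta\le n|I|/m+1$. For $L\ge8/\varepsilon$, Lemma 3.3 and Chebyshev's inequality give the hypothesis of Lemma 3.2 with $\Delta=O(S(Y)/n)$. For smaller $L$, the hypothesis holds as soon as $\Delta\ge8/\varepsilon$. ∎

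### 3.1 Consequence: The Worst-Case Query Time

**Corollary 3.4.** *Consider multiply-shift with $P\ge mu$, modular hashing with $p\ge mu$ and $p\equiv-1\pmod m$, or real hashing with any fine seed.*

1. *If $u=n^{1+\beta+o(1)}$ for a fixed $\beta>0$, then $T(n,u)$ is given by (1).*
2. *For every $u$, the time $T(n,u)$ is at most (2). It is given by (2) once $u$ is large enough in terms of $n$.*

*Proof.* By Reduction 1, it suffices to treat fine seeds. Splitting $Y$ by sign gives $S(Y)\le4n\Gamma(n,u)$, so Theorem 3.1 yields $T(n,u)=O(\Gamma(n,u)\log n)$. Corollary 2.5 gives the lower bounds. Now apply Theorems 2.1 and 2.2, whose $o(1)$ terms absorb the logarithmic factors. ∎

## 4 The Prime in Modular Hashing

We now drop the congruence condition on $p$. As in [2], a large modulus lets us pass to a continuous seed.

**Lemma 4.1.** *Let $p\ge m^3u$ be prime, and let $\sigma=-p\bmod m$. The expected cost under $h^{\rm mod}$ is within $O(1)$ of the expected cost under $\sigma h_{a,b}\bmod m$, where $a,b$ are independent and uniform on $\mathbb T$.*

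*Proof.* By Lemma 2.3, the first expectation is the second with $a,b$ restricted to $\frac1p\mathbb Z/\mathbb Z$. As a function of either $a$ or $b$, with the other fixed, the cost is a step function with values in $[1,m]$ and at most $(n+1)mu\le m^2u$ jumps. Replacing a grid average by an integral thus changes it by $O(m^3u/p)$. Do this once for each variable. ∎

We work in this model for the rest of the section. After the query is moved to $0$, the variables $a,b$ are still independent and uniform. Given $b$, each offset
$$w_y=\sigma\big(h_{a,b}(y)-h_{a,b}(0)\big)\bmod m$$
is uniform on $\mathbb Z_m$. In particular, $\mathbb E[Z_I\mid b]=n|I|/m$.

### 4.1 No Prime Is Much Worse

**Theorem 4.2.** *For every prime $p\ge m^3u$, modular hashing satisfies*
$$T(n,u)\le\exp\Big(O\big(\sqrt{\log u/\log\log u}\big)\Big).$$

A window now corresponds to a union of scattered arcs, so we bound the variance by Fourier analysis. For a finite set $B$ of nonzero integers, let
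$$r_B(z)=|\{(k,y)\in B\times Y:ky=z\}|,\qquad \|B\|=\Big(\sum_zr_B(z)^2\Big)^{1/2}.$$
The quantity $\|B\|$ is monotone, subadditive under unions, and unchanged by dilating $B$. Write $F(N)$ for a factor of the form $\exp(O(\sqrt{\log N/\log\log N}))$. The next lemma uses a weighted Cauchy–Schwarz argument of the kind found in [11, 16].

**Lemma 4.3.** *Let $N\ge u$, $V\ge1$, and $B\subseteq[-N,N]\setminus\{0\}$. Suppose that each $d\ge1$ divides $O(V/d+1)$ elements of $B$. Then $\|B\|^2\le nVF(N)$.*

*Proof.* Let $d(k)$ be the largest divisor of $k$ that is at most $V$. Either $|k|=d(k)$, or there is a prime $\pi$ with $\pi d(k)\mid k$ and $\pi d(k)>V$. An integer $z$ with $0<|z|\le N^2$ has $O(\log N)$ prime factors. So, for each $d$, only $O(\log N)$ elements $k\in B$ satisfy both $k\mid z$ and $d(k)=d$.

For any positive weights $f(d)$, the Cauchy–Schwarz inequality now gives
$$r_B(z)^2\le O(\log N)\Big(\sum_{d\mid z}f(d)\Big)\sum_{k\in B:\ z/k\in Y}\frac1{f(d(k))}.$$
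Each $d\le V$ equals $d(k)$ for $O(V/d)$ elements of $B$. Summing over $z$, we obtain
$$\|B\|^2\le O(nV\log N)\cdot\max_{0<z\le N^2}\sum_{d\mid z}f(d)\cdot\sum_{d\le N}\frac1{df(d)}. \tag{5}$$

Let $M=\sqrt{\log N\log\log N}$. Take $f$ completely multiplicative, with $f(\pi)=\pi^{-1/2}$ for primes $\pi\le\log N$ and $f(\pi)=\min(1/2,(\log\pi)/M)$ for larger primes. Both $f(\pi)$ and $1/(\pi f(\pi))$ are at most $2^{-1/2}$. By their Euler products, the logarithms of the two sums in (5) are at most a constant times
$$\sum_{\pi\le\log N}\pi^{-1/2}+\frac{\log N}{M}+\sum_{\pi\le N}\frac1\pi+M\sum_{\pi>\log N}\frac1{\pi\log\pi}=O\left(\sqrt{\frac{\log N}{\log\log N}}\right).\qquad∎$$

Let $c=\sigma^{-1}\bmod m$. The lattice $\mathcal L=\{(k,e)\in\mathbb Z^2:e\equiv ck\pmod m\}$ has covolume $m$. Let $B(K,E)$ be the set of nonzero first coordinates of its points in the box $Q=[-K,K]\times[-E,E]$.

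**Lemma 4.4.** *If $K\ge m$ and $1\le E\le m$, then $\|B(K,E)\|^2\le n(KE/m)F(Ku)$.*

*Proof.* Put $V=KE/m$. Let $B_j$ be the set of nonzero first coordinates of the primitive vectors of $\mathcal L$ in $Q/j$. Then $B(K,E)\subseteq\bigcup_{j\ge1}jB_j$.

By Pick's theorem, a convex region of area $A$ contains at most $2A/D+2$ points of a lattice of covolume $D$, unless these points are collinear. The box $Q/j$ has area $4mV/j^2$, and the condition $d\mid k$ defines a sublattice of covolume $md$. A line through the origin contains at most two primitive vectors of $\mathcal L$. Hence $d$ divides $O(V/(j^2d)+1)$ elements of $B_j$. For $j\le2\sqrt V$, Lemma 4.3 gives $\|B_j\|\le\sqrt{nVF(Ku)}/j$.

For $j>2\sqrt V$, the nested boxes $Q/j$ have area less than $m$, so their lattice points lie on a single line. The sets $jB_j$ for these $j$ therefore lie in one dilate of $\{\pm1,\dots,\pm J\}$, where
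$$J\le|\mathcal L\cap Q|\le(2E+1)(2K/m+1)\le9V .$$
Lemma 4.3 bounds the norm of that set by $\sqrt{nVF(Ku)}$. Adding all these bounds loses a factor $O(\log 2V)$, which $F$ absorbs. ∎

*Proof of Theorem 4.2.* Fix $b$ and a window $I$. Then $Z_I=\sum_{y\in Y}\mathbf 1_W(ay)$, where $W$ is a translate of $\bigcup_{i\in I}[ci/m,(ci+1)/m)$. For $k\ne0$, let $e$ be the residue of $ck$ modulo $m$ of least absolute value. Summing a geometric series gives
$$|\widehat{\mathbf 1_W}(k)|\le\min\Big(\frac1m,\frac1{|k|}\Big)\min\Big(|I|,\frac m{2|e|}\Big).$$
Let $i,j\ge0$ be minimal with $|k|\le2^im$ and $|e|\le2^jm/|I|$. Then $2^j\le|I|$, and the coefficient is $O(2^{-i-j}|I|/m)$. Parseval's identity, the triangle inequality, and Lemma 4.4 yield
$$\sqrt{\operatorname{Var}(Z_I\mid b)}\le O\Big(\frac{|I|}m\Big)\sum_{i,j}2^{-i-j}\big\|B(2^im,2^jm/|I|)\big\|\le\sqrt{|I|}\sum_{i,j}2^{-(i+j)/2}F(2^imu).$$
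Since $m=O(u)$, we have $F(2^imu)\le e^{O(\sqrt i)}F(u)$. The series converges, and so $\operatorname{Var}(Z_I\mid b)\le|I|F(u)$. Chebyshev's inequality and Lemma 3.2 complete the proof. ∎

Primes $p\equiv-1\pmod m$ exist in arbitrarily large sizes. So, by Corollary 3.4, Theorem 4.2 is optimal for $u=n^{1+\beta}$ up to the constant in the exponent.

### 4.2 A Random Prime Is Much Better

Some condition on $p$ is necessary for the lower bound.

**Theorem 4.5.** *Let $m$ be prime and $P\ge m^3u$. Fix $X$ and $q$, and then choose $p$ uniformly among the primes in $[P,2P]$. With the expectation taken over $p$, $s$, and $t$, modular hashing satisfies*
$$\mathbb E[\operatorname{cost}]=O\big(\log n\,(\log\log n)^2\big).$$

We use Gál's theorem [9], which states that any $n$ distinct positive integers satisfy $\sum_{x,y}\gcd(x,y)^2/(xy)=O(n(\log\log n)^2)$.

*Proof.* By the Brun–Titchmarsh inequality and the prime number theorem, $\sigma=-p\bmod m$ takes each nonzero value with probability $O(1/m)$. By Lemma 4.1, we may therefore take $\sigma$ uniform on $\mathbb Z_m\setminus\{0\}$ and $a,b$ uniform on $\mathbb T$, at the cost of a constant factor.

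We verify the hypothesis of Lemma 3.2 with $\Delta=O((\log\log n)^2)$. For $I=\{0\}$ it follows from Markov's inequality. For the other windows it suffices to show that every pair $x,y\in Y$ of height $H$ satisfies
$$\operatorname{Cov}\big(\mathbf 1[w_x\in I],\mathbf 1[w_y\in I]\big)=O\Big(\frac{|I|}m\Big(\frac1{H^2}+\frac1m\Big)\Big). \tag{6}$$
Indeed, Gál's theorem then gives $\operatorname{Var}Z_I=O(|I|(\log\log n)^2)$.

Assume that $|x'|=H$. Write $m\{ga\}=\eta+\tau$, with $\eta\in[m]$ and $\tau\in[0,1)$ independent and uniform. Set $\xi_x=\lfloor\{mb\}+x'\tau\rfloor$, and define $\xi_y$ likewise. Then $w_x\equiv\sigma(x'\eta+\xi_x)$ and $w_y\equiv\sigma(y'\eta+\xi_y)$. Given $\sigma,\tau,b$, the pair $(w_x,w_y)$ is thus uniform on the line
$$\{(i,j)\in\mathbb Z_m^2:\ y'i-x'j=\sigma v\},\qquad v=y'\xi_x-x'\xi_y .$$
The integer $\xi_x$ is uniform modulo $H$, and hence so is $v$. Also $|v|\le2H$. It follows that $\rho=\Pr[m\mid v]$ is at most $1/H+4/m$. When $m\nmid v$, the line is uniform among the $m-1$ parallel lines that miss the origin.

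Suppose that the line through the origin contains $|I|^2/m+D$ points of $I^2$. The covariance in (6) then equals
$$\frac Dm\Big(\rho-\frac{1-\rho}{m-1}\Big)=O\Big(\frac{|D|}m\Big(\frac1H+\frac1m\Big)\Big).$$
If $H\ge m$, the trivial bound $|D|\le|I|$ proves (6).

If $H<m$, consider the lattice $\{(i,j)\in\mathbb Z^2:y'i\equiv x'j\pmod m\}$, which has covolume $m$. Let $\lambda$ be the least sup-norm of its nonzero vectors. Such a vector either is a multiple of $(x',y')$ or has $|y'i-x'j|\ge m$. So $\lambda\ge\min(H,m/(2H))$.

If $\lambda\le|I|$, the standard count of lattice points in a square gives $D=O(|I|/\lambda)$. If $\lambda>|I|$, then $I^2$ contains no lattice point, because $0\notin I$. In that case $|D|=|I|^2/m\le|I|/\lambda$, since $\lambda\le\sqrt m$ by Minkowski's theorem. Either way, $D=O(|I|(1/H+H/m))$, which proves (6). ∎

## Appendix A: GCD Sums in a Polynomial Range

We prove Theorem 2.2 as two lemmas. In this appendix $p$ ranges over primes, and $u=n^{1+\beta+o(1)}$. Put
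$$\nu=\log\log n,\qquad \ell=\frac{\log n}{\nu},\qquad \Phi(z)=\int_1^\infty\frac{dt}{t(t-1+z)}=\frac{\log z}{z-1},$$
with $\Phi(1)=1$. The function $(1+\beta z)\Phi(z)$ tends to infinity as $z\to0$ and as $z\to\infty$. Fix a minimizer $z$, so that $\kappa(\beta)=2\sqrt{(1+\beta z)\Phi(z)}$.

The upper bound proves an inequality for one prime and then tensorizes it, as in Bonami's proof of hypercontractivity [3].

**Lemma A.1.** $\log\Gamma(n,u)\le(\kappa(\beta)+o(1))\sqrt\ell$.

*Proof.* Let $Y\subseteq\{1,\dots,u-1\}$ have $n$ elements. Set
$$\lambda=\sqrt{\frac{\Phi(z)}{(1+\beta z)\ell}},\qquad \delta=\frac\lambda\nu,\qquad \eta=z\lambda,\qquad r=\frac2{1+\delta}.$$
For $i,j\ge0$, let $K_p(i,j)=c_ic_j\,p^{-|i-j|/2}$, where $c_0=1$ and $c_i=e^{-\eta/2}$ for $i\ge1$. Let $M_p$ be the supremum of $\sum_{i,j}K_p(i,j)f_if'_j$ over nonnegative sequences with $\|f\|_r=\|f'\|_r=1$.

Let $\omega(x)$ count the distinct prime factors of $x$, let $v_p(x)$ be the exponent of $p$ in $x$, and put $G(x)=\mathbf 1_Y(x)e^{\eta\omega(x)/2}$. Then
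$$S(Y)=\sum_{x,y}G(x)G(y)\prod_{p<u}K_p(v_p(x),v_p(y))\le\|G\|_r^2\prod_{p<u}M_p . \tag{7}$$
To see the inequality, fix the exponents of all primes but one and apply the definition of $M_p$. This replaces $G$ by its $\ell^r$-norm along that coordinate. The kernels are nonnegative, so the step can be repeated for each prime.

*The norm of $G$.* Let $W=\ell/\nu$, so that $\log W\sim\nu$. We have
$$\sum_{x<u}W^{\omega(x)}\le u\prod_{p<u}(1+W/p)=u\,n^{o(1)}.$$
Since $r\eta/2\le\log W$, the power-mean inequality gives
$$\|G\|_r^2\le n^{1+\delta}\Big(\frac1n\sum_{x\in Y}W^{\omega(x)}\Big)^{\eta/\log W}\le n\exp\big((1+\beta z+o(1))\lambda\ell\big). \tag{8}$$

*One prime.* The kernel $K_p$ is positive semidefinite, so we may take $f'=f$. Let $s=\sum_{i\ge1}f_i^r$ and $\rho_p=1/(\sqrt p-1)$. The diagonal terms sum to at most $1-s+e^{-\eta}s^{1+\delta}$. Since $\sum_if_i^2\le1$ and $\sum_{i\ge1}f_i^2\le s$, the other terms sum to at most $2\rho_p\sqrt s$ by Cauchy–Schwarz. Therefore
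$$M_p\le1+\max_{0\le s\le1}\Big(2\rho_p\sqrt s-s\big(1-e^{-\eta}s^\delta\big)\Big). \tag{9}$$
For $p\le\log n$ we use $M_p\le1+2\rho_p$. These primes contribute $O(\sqrt{\log n}/\nu)=o(\sqrt\ell)$ to $\sum_p\log M_p$.

For $p>\log n$, write $p=(\log n)^{t_p}$. If $s>(\log n)/p$, then $\sqrt s\,(1-e^{-\eta})=\Omega(\sqrt{\nu/p})$. This exceeds $2\rho_p$ for large $n$, so the expression maximized in (9) is negative. If $s\le(\log n)/p$, then $e^{-\eta}s^\delta\le e^{-\lambda(t_p-1+z)}$. Maximizing a quadratic in $\sqrt s$ gives
$$M_p-1\le\frac{\rho_p^2}{1-e^{-\lambda(t_p-1+z)}}\le\frac{1+o(1)}p\Big(1+\frac1{\lambda(t_p-1+z)}\Big).$$

*All primes.* Mertens' theorem gives $\sum_{\log n<p\le(\log n)^t}1/p=\log t+O(1/\nu)$, uniformly for $t\ge1$. By partial summation,
$$\sum_{p<u}\log M_p\le\Phi(z)/\lambda+o(\sqrt\ell).$$
Together with (7) and (8), this bounds $\log(S(Y)/n)$ by
$$(1+\beta z)\lambda\ell+\Phi(z)/\lambda+o(\sqrt\ell)=(\kappa(\beta)+o(1))\sqrt\ell.\qquad∎$$

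The lower bound selects primes from blocks, following [4, 5]. We choose the number taken from each block so that the constraints on cardinality and on size are both met.

**Lemma A.2.** $\log\Gamma(n,u)\ge(\kappa(\beta)-o(1))\sqrt\ell$.

*Proof.* Define
$$\psi(t)=\frac{1+\beta z}{\Phi(z)}\cdot\frac1{t(t-1+z)^2}.$$
The minimality of $z$ gives $\beta\Phi(z)+(1+\beta z)\Phi'(z)=0$, which is the first identity below. The second follows because $\int_1^\infty(t-1+z)\psi=1+\beta z$, and the third is direct:
$$\int_1^\infty\psi=\beta,\qquad\int_1^\infty(t-1)\psi=1,\qquad 2\int_1^\infty\sqrt{\psi/t}=\kappa(\beta). \tag{10}$$

Fix a small $\gamma>0$, and write $\int_\gamma$ for integration over $[1+\gamma,1/\gamma]$. For each integer $i$ with $t_i=\gamma i/\nu$ in this interval, put $P_i=e^{\gamma i}=(\log n)^{t_i}$. Let block $i$ consist of the primes in $(e^{-\gamma}P_i,P_i]$. By the prime number theorem, its size is
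$$N_i\sim\frac{(1-e^{-\gamma})P_i}{t_i\nu},$$
uniformly in $i$. Let $k_i=\lfloor\psi(t_i)\gamma\ell/\nu\rfloor$. Let $A$ be the set of products of exactly $k_i$ distinct primes from each block.

We have $N_i/k_i=(\log n)^{t_i-1+o(1)}$, so $\log\binom{N_i}{k_i}=(t_i-1+o(1))k_i\nu$. Riemann sums of mesh $\gamma/\nu$ give
$$\frac{\log|A|}{\log n}=\int_\gamma(t-1)\psi+o(1),\qquad \frac{\log\max A}{\log n}\le\int_\gamma t\psi+o(1).$$
By (10), there is a constant $c>0$, depending on $\gamma$ and $\beta$, such that $|A|\le n^{1-c}$ and $\max A\le|A|\,n^{\beta-c}$ for large $n$.

Next let $j_i=\lfloor\sqrt{k_iN_i/P_i}\rfloor$. Then $j_i\to\infty$ and $j_i=o(k_i)$, uniformly in $i$. Given $x\in A$, exchange $j_i$ of its primes in each block for unused primes of that block. Every resulting $y\in A$ has $\gcd(x,y)/\sqrt{xy}\ge\prod_iP_i^{-j_i}$. By Stirling's formula,
$$\frac{S(A)}{|A|}\ge\prod_i\binom{k_i}{j_i}\binom{N_i-k_i}{j_i}P_i^{-j_i}=\exp\Big((2+o(1))\sum_ij_i\Big).$$
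Another Riemann sum gives
$$\sum_ij_i\sim\sqrt{\frac{1-e^{-\gamma}}\gamma}\cdot\sqrt\ell\int_\gamma\sqrt{\psi/t}.$$

Finally, dilate $A$ by each of the first $\lfloor n/|A|\rfloor$ primes above $(\log n)^{1/\gamma}$. These dilates are disjoint and have between $n/2$ and $n$ elements in total. Their elements are at most $n^{1+\beta-c+o(1)}<u$. Extend their union to an $n$-element set $Y\subseteq\{1,\dots,u-1\}$. Then $S(Y)/n\ge S(A)/(2|A|)$. Let $n\to\infty$ and then $\gamma\to0$, and use the last identity in (10). ∎

Lemmas A.1 and A.2 together prove Theorem 2.2.
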